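\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\Tails}{Tails}
\newcommand{\uHom}{\underline{\Hom}}
\newcommand{\uExt}{\underline{\Ext}}
\newcommand{\mm}{\mathfrak{m}}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Four dimensional regular domains are noetherian]{Four dimensional Artin-Schelter regular domains are noetherian}
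\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Artin-Schelter regular algebra, noetherian ring, Hilbert series, Auslander condition}
\subjclass{Primary 16E65, 16P40, 16S38}

\begin{document}

\begin{abstract}
We prove that every Artin-Schelter regular domain of global dimension four which is generated in degree one is noetherian, Auslander regular and Cohen-Macaulay. No classification, point scheme or normal element is used. The proof rests on an inequality between the Betti numbers and the Castelnuovo function of a module which need not be finitely presented, and on a gap theorem for the growth of modules.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $k$ be an algebraically closed field of any characteristic. Hilbert proved two finiteness theorems for the ring $k[x_1,\ldots,x_d]$, the basis theorem and the syzygy theorem. Artin and Schelter \cite{AS} took the second one, together with polynomial growth and the self-duality of the Koszul complex, as the definition of a non-commutative polynomial ring (see \S\ref{sec-reg}). It is a basic open problem whether the first one follows: is every Artin-Schelter regular algebra noetherian? We refer to \cite{Ro} for a survey.

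In dimension three the answer is positive \cite{ATV1,St1,St2}. The proof classifies the algebras and exhibits a normal element in each of them. The theory of modules \cite{ATV2}, and in particular the study of ideal classes and their Hilbert series \cite{DV,NS}, is built on this result.

In dimension four there is no classification. The noetherian property has been established one family at a time, for example for Sklyanin algebras \cite{SS}, central extensions of three dimensional algebras \cite{LSV}, double extensions \cite{ZZ}, and regular domains with an additional grading \cite{LPWZ,RZ}. General results, such as those on point and line modules in \cite{SV}, carry the hypothesis that the algebra is noetherian, Auslander regular and Cohen-Macaulay. We show that for domains all three properties are automatic.

\begin{theoremA}
Let $A$ be an Artin-Schelter regular algebra of dimension four which is generated in degree one and is a domain. Then $A$ is left and right noetherian.
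\end{theoremA}

For a non-zero module $M$ let $j(M)$ be the least $i$ such that $\uExt^i_A(M,A)\ne0$.

\begin{theoremB}
Let $A$ be as in Theorem A and let $M\neq 0$ be a finitely generated graded $A$-module. Then
\[
j(M)+\GKdim M=4\qquad\text{and}\qquad \GKdim\uExt^i_A(M,A)\le 4-i\quad(0\le i\le 4).
\]
Hence $A$ is Auslander regular and Cohen-Macaulay.
\end{theoremB}

The three dimensional version of Theorem B is in \cite{ATV2,Le}. As far as we know, Theorem B is new even for algebras which are assumed to be noetherian.

By \cite[Theorem 3.9]{ATV2} a noetherian regular algebra whose global dimension and Gelfand-Kirillov dimension are both four is a domain. We obtain the following.

\begin{corollary}
Let $A$ be an Artin-Schelter regular algebra, generated in degree one, of global dimension and Gelfand-Kirillov dimension four. The following are equivalent.
\begin{enumerate}
\item $A$ is a domain.
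\item $A$ is noetherian.
\item $A$ is noetherian, Auslander regular and Cohen-Macaulay.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not prove that every four dimensional regular algebra is a domain. This is conjectured, and we use it from the start in order to have a quotient division ring.
\end{remark}

Theorems A and B are deduced from the following gap theorem. In it the module is not assumed to be finitely presented.

\begin{theoremC}
Let $A$ be as in Theorem A. There is an $\epsilon>0$ with the following property. If $M$ is a finitely generated graded $A$-module with $\dim_kM_n\le\epsilon n^2$ for $n\gg0$, then $M$ has a finite resolution by finitely generated free modules, and $\dim_kM_n=O(n)$.
\end{theoremC}

Let us describe the proof. For a module $W$ define integers $s_n(W)$ by
\[
\sum_n s_n(W)t^n=\frac{h_W(t)}{(1-t)^2h_A(t)} .
\]
For a finite set of points in the plane this is the Castelnuovo function. De Naeghel and Van den Bergh \cite[Theorem C]{DV} obtain the restrictions on such functions by comparing \emph{ranks} in the truncations of a minimal resolution of length one, a method which goes back to \cite{ATV2,Aj}. This method also applies to resolutions with infinitely many generators, and there it proves that the number of generators is finite. In dimension four we need resolutions of length two. For these we compare \emph{degrees}, following the pattern of the functionals of Eisenbud and Schreyer \cite{ES}. The outcome (Proposition \ref{prop-small}) is that Theorem C holds for all quotients of a finitely presented module of small growth.

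We then take a minimal counterexample to Theorem C. A count of linear conditions shows that it has a non-zero annihilator, and that we may assume it has an injective endomorphism of positive degree. If its Hilbert function is unbounded, the degree inequality for its saturation gives a contradiction. If the Hilbert function is bounded, we use an argument in the spirit of Golod and Shafarevich. Theorem C is reminiscent of Smoktunowicz's gap theorem for graded domains \cite{Sm}, which we do not use.

To pass from Theorem C to Theorems A and B we show that $\uExt^1_A(-,A)$ vanishes on modules of linear growth. Local duality then yields that $A$ is graded coherent. A second count of linear conditions and the double $\Ext$ spectral sequence of \cite{ATV2,Le} complete the proof.

\section{Notations and conventions}

Unless we say otherwise, modules are graded right modules and elements are homogeneous. Our hypotheses are left-right symmetric, so each result is also available for left modules. We write $\Hom$ and $\Ext$ for the groups in the graded category, and $\uHom$, $\uExt$ for their sums over all shifts, where $M(n)_i=M_{n+i}$. The graded $k$-dual of $M$ is $M^\vee$.

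A module is \emph{locally finite} if all $M_n$ are finite dimensional, and then $h_M(t)=\sum_n\dim M_n\,t^n$. It is \emph{left} (\emph{right}) \emph{bounded} if $M_n=0$ for $n\ll0$ ($n\gg0$). It has \emph{bounded growth} if $\sup_n\dim M_n<\infty$. We put
\[
\beta_{i,n}(M)=\dim\Tor_i^A(M,k)_n,\qquad E^iM=\uExt^i_A(M,A).
\]
A module is \emph{perfect} if it has a finite resolution by finitely generated free modules. A left bounded module has a minimal free resolution, so it is perfect if and only if $\sum_{i,n}\beta_{i,n}<\infty$. If two terms of a short exact sequence are perfect then so is the third.

The letter $F$ always denotes a finitely generated free module. For a sequence of non-negative numbers we put
\[
\av(c_n)=\limsup_{t\to1^-}\,(1-t)\sum_{n\ge0}c_nt^n .
\]

\section{Preliminaries}

\subsection{Artin-Schelter regular algebras}\label{sec-reg}

\begin{definition}
A connected graded $k$-algebra $A$ is \emph{Artin-Schelter regular of dimension $d$} if it has global dimension $d$, the function $\dim A_n$ is bounded by a polynomial, $\uExt^i_A(k,A)=0$ for $i\ne d$, and $\uExt^d_A(k,A)=k(l)$ for some $l$.
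\end{definition}

From now on $A$ is as in Theorem A. The following facts need no chain condition. The module $k$ is perfect on both sides and its two minimal resolutions are dual to each other \cite[Proposition 3.1]{SZ}. Hence finite dimensional modules are perfect, and for every module $M$
\begin{equation}\label{eq-tor}
\Tor_i^A(M,k)\cong\uExt_A^{4-i}(k,M)(-l).
\end{equation}
In particular a left bounded module with zero socle has projective dimension at most three.

Put $V_i=\Tor_i^A(k,k)$. The minimal bimodule resolution of $A$ has terms $A\otimes V_i\otimes A$, and $A$ is skew Calabi-Yau \cite[Lemma 1.2]{RRZ}. So by Van den Bergh duality \cite{VdB} there is a graded automorphism $\nu$ of $A$ such that
\begin{equation}\label{eq-cy}
\Ext^{4-i}_A(S,T)^*\cong\Ext^i_A(T,S^\nu)
\end{equation}
for finite dimensional \emph{ungraded} modules $S$ and $T$, with $\Ext$ taken in the ungraded category.

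\subsection{Local cohomology}

Put
\[
H^i_\mm(M)=\varinjlim\uExt^i_A(A/A_{\ge n},M),\qquad H^i(M)=\varinjlim\uExt^i_A(A_{\ge n},M),\qquad\omega M=H^0(M).
\]
We have $H^i(M)=H^{i+1}_\mm(M)$ for $i\ge1$, and an exact sequence
\[
0\to H^0_\mm(M)\to M\to\omega M\to H^1_\mm(M)\to0 .
\]
Each element of $H^i_\mm(M)$ generates a finite dimensional module, and $\uExt^i_A(k,\omega M)=0$ for $i=0,1$. If $\pi$ is the quotient functor to $\Tails(A)$ \cite{AZ}, then $\Hom(\pi N,\pi M)=\Hom_A(N,\omega M)$.

Since the $A/A_{\ge n}$ are perfect, local cohomology commutes with direct limits and is the derived tensor product with the local cohomology of $A$. The latter is $A^\vee(l)$, twisted by an automorphism and placed in degree four. So for \emph{every} module $M$ we have, up to a shift and a twist,
\begin{equation}\label{eq-ld}
H^i_\mm(M)^\vee\cong E^{4-i}M .
\end{equation}
If $M$ is perfect then all $H^i_\mm(M)$ are therefore locally finite and right bounded. The converse is a form of Castelnuovo-Mumford regularity (compare \cite{Jo}).

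\begin{lemma}\label{lem-crit}
Let $M$ be left bounded and locally finite with zero socle. If all $H^i_\mm(M)$ are locally finite then $M$ is perfect.
\end{lemma}

\begin{proof}
Consider the spectral sequence $\uExt^j_A(k,H^i_\mm(M))\Rightarrow\uExt^{i+j}_A(k,M)$. We show by descending induction on $i\ge1$ that $N=H^i_\mm(M)$ is right bounded. The term $\uExt^4_A(k,N)$ has total degree greater than four. It emits no differentials, and those it receives come from right bounded terms. So it is right bounded. By \eqref{eq-tor} this means that $N_{\ge n}=N_nA$ for some $n$, and $N_nA$ is finite dimensional.

It follows that $\uExt^*_A(k,M)$ is right bounded. By \eqref{eq-tor}, $\Tor^A_*(M,k)$ is finite dimensional.
\end{proof}

\begin{lemma}\label{lem-points}
Let $U$ be perfect of bounded growth. If $\omega U$ is left bounded then $U$ is finite dimensional.
\end{lemma}

\begin{proof}
The map $U\to\omega U$ has finite dimensional kernel and cokernel. So suppose that $U=\omega U\ne0$. For $m\gg0$ put $N=U_{\ge m}(m)$. Its Betti numbers are computed by a complex $N\otimes V_\bullet$. Hence they vanish outside the degrees $0,\ldots,l$ and are bounded independently of $m$. We restrict to an infinite set of $m$ for which they are the same.

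The modules $E^3N$ are then cokernels of maps $P_2^*\to P_3^*$ between two fixed finitely generated free left modules. We have $H^1_\mm(N)=(U/U_{\ge m})(m)$. So by \eqref{eq-ld} these cokernels are finite dimensional, and their top degree tends to infinity with $m$.

In the affine space $\Hom_A(P_2^*,P_3^*)$ the maps whose cokernel is non-zero in degree $n$ form a closed subset. For $n\gg0$ these subsets decrease with $n$, so they become stationary. This is a contradiction.
\end{proof}

\subsection{Hilbert series}\label{sec-hilb}

We have $h_A(t)=1/p(t)$, where $p(t)=\sum_i(-1)^ih_{V_i}(t)=t^lp(t^{-1})$. As $A$ has polynomial growth, the zeros of $p$ are roots of unity \cite{SZ}. For a perfect module $M$ the function
\[
\chi_M(n)=\sum_i(-1)^i\dim H^i(M)_n
\]
is a quasi-polynomial, since it is additive and this holds for $M=A$. It equals $\dim M_n$ for $n\gg0$. The order of the pole of $h_M$ at $t=1$ is $\GKdim M$. If $M$ is infinite dimensional, this is one more than the degree of $\chi_M$.

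\begin{lemma}
We have $\GKdim A=4$.
\end{lemma}

\begin{proof}
Since $p$ is palindromic, its order of vanishing at $1$ is even. The spaces $V_1$ and $V_3$ live in the single degrees $1$ and $l-1$, so by Descartes' rule of signs this order is at most four. It is not zero, since $A$ is infinite dimensional. Suppose it is two and take $0\ne a\in A_1$. Then $U=A/aA$ is perfect, infinite dimensional and of bounded growth, and $\omega U=U$ by \eqref{eq-ld}. This contradicts Lemma \ref{lem-points}.
\end{proof}

\subsection{Rank and degree}\label{sec-deg}

A domain of polynomial growth satisfies the Ore conditions, so $A$ has a graded quotient division ring $Q$. We put $\rk M=\dim_QM\otimes_AQ$ and call $M$ \emph{torsion} if $\rk M=0$. Since $Q$ is injective, a torsion module satisfies
\begin{equation}\label{eq-e1}
E^0M=0,\qquad E^1M=\uHom_A(M,Q/A).
\end{equation}
A submodule of rank $r<\infty$ of a free module embeds, by projection, in the sum of $r$ of the rank one summands.

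Fix a sequence $t\to1^-$ and a non-principal ultrafilter on it. For a subquotient $M$ of a finitely generated module we define, along this ultrafilter,
\[
\deg M=\lim\frac{p(t)h_M(t)-\rk M}{1-t}.
\]
This is a real number. Indeed, a submodule of $F$ lies between two finitely generated free modules of its own rank, so for such a submodule the fraction is bounded. The general case follows by taking differences.

The degree is additive on short exact sequences and non-negative on torsion modules. We have $\deg M(n)=\deg M+n\rk M$, and $\deg(A/aA)=\deg a$ for $a\ne0$. We will use two further properties.
\begin{enumerate}
\item[(D1)] If $M$ is generated by finitely many elements of degree $\le n$ then $\deg M(n+1)\ge\rk M$.
\item[(D2)] If $M$ has finite rank and embeds in a free module generated in degrees $>n$ then $\deg M(n+1)\le0$.
\end{enumerate}
For (D1), note that some of the generators span a free submodule with torsion quotient. For (D2), use a projection as above.

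The degree of a perfect module is an integer. If $M$ is perfect and torsion then dualizing a resolution gives
\begin{equation}\label{eq-degdual}
\deg M=\deg E^1M-\deg E^2M+\deg E^3M,
\end{equation}
since $E^4M$ is finite dimensional.

\section{Inequalities for Betti numbers}

\subsection{Truncated resolutions}

Let $M$ be left bounded and locally finite, with minimal free resolution $P_\bullet$. The summands generated in degrees $\le n$ form a subcomplex $P_\bullet^{\le n}$ of finitely generated free modules. Put
\[
M^{[n]}=\coker(P_1^{\le n}\to P_0^{\le n}).
\]
Then $M=\varinjlim M^{[n]}$. By minimality, the generators of degree $n$ span a free direct summand of $M^{[n]}$ of rank $\beta_{0,n}(M)$, and the generators of lower degree span a complement. Define integers $r_n(M)$ and $s_n(M)$ by
\[
\frac{p(t)h_M(t)}{1-t}=\sum_nr_n(M)t^n,\qquad\frac{p(t)h_M(t)}{(1-t)^2}=\sum_ns_n(M)t^n .
\]

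\begin{lemma}\label{lem-trunc}
\begin{enumerate}
\item If $P_i$ is finitely generated for $i\ge2$ then $r_n(M)=\rk M^{[n]}$ for $n\gg0$.
\item If $P_i$ is finitely generated for $i\ge3$ then $s_n(M)\ge\deg M^{[n]}(n+1)$ for $n\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H_i$ be the homology of $P^{\le n}_\bullet$. From $p(t)h_M(t)=\sum(-1)^i\beta_{i,j}(M)t^j$ we get
\[
r_n(M)=\sum_i(-1)^i\rk H_i,\qquad s_n(M)=\sum_i(-1)^i\deg H_i(n+1).
\]
We have $H_0=M^{[n]}$ and $H_i=H_{i+1}(P_\bullet/P^{\le n}_\bullet)$ for $i\ge1$. Let $n\gg0$. In case (1) this gives $H_i=0$ for $i\ge1$. In case (2) it gives $H_i=0$ for $i\ge2$ and $H_1\subset P_2/P_2^{\le n}$, so that $\deg H_1(n+1)\le0$ by (D2).
\end{proof}

\begin{proposition}\label{prop-rank}
A submodule $K\subset F$ is perfect in each of the following cases.
\begin{enumerate}
\item $\Tor_i^A(K,k)$ is finite dimensional for $i\ge2$.
\item $K$ is finitely generated and $F/K$ has zero socle.
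\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $n\gg0$ the elements of $K$ of degree $<n$ generate a submodule of full rank. So Lemma \ref{lem-trunc} gives $r_n(K)-\rk K\ge\beta_{0,n}(K)\ge0$. As $\deg K$ is finite, the series $\sum_{n\ge0}(r_n(K)-\rk K)$ converges. Hence for $n\gg0$ we have $r_n(K)=\rk K$ and $\beta_{0,n}(K)=0$. Since $r_n-r_{n-1}=\beta_{0,n}-\beta_{1,n}$ for $n\gg0$, also $\beta_{1,n}(K)=0$ for $n\gg 0$.

(2) Here $K$ has projective dimension at most two. Apply (1) to its first syzygy.
\end{proof}

\begin{proposition}\label{prop-ineq}
Let $J\subset K\subset F$. Assume that $J$ is finitely generated, $F/J$ is torsion, and $F/K$ has zero socle. Then
\begin{equation}\label{eq-main}
s_n(F/K)+\beta_{0,n}(K)\le\deg(F/J)\qquad\text{for }n\gg0 .
\end{equation}
Consequently
\begin{equation}\label{eq-av}
\av(\beta_{0,n}(K))\le\deg(F/J).
\end{equation}
\end{proposition}

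\begin{proof}
Lemma \ref{lem-trunc}(2) applies to $K$. Lift a finite set of generators of $J$ to $P_0$, and for $n\gg0$ let $J^n\subset K^{[n]}$ be the submodule they generate. The $J^n$ form a system of surjections with direct limit $J$. So for $n\gg0$ the kernel of $J^n\to J$ is torsion, and
\[
\deg J^n(n+1)\ge\deg J(n+1).
\]
The module $K^{[n]}/J^n$ is generated in degrees $\le n$, and for $n\gg0$ its rank is at least $\beta_{0,n}(K)$. By (D1)
\[
s_n(K)\ge\deg K^{[n]}(n+1)\ge\deg J(n+1)+\beta_{0,n}(K).
\]
Subtracting this from $s_n(F)=\deg F(n+1)$, which holds for $n\gg0$, gives \eqref{eq-main}. Finally \eqref{eq-av} follows since $\sum_ns_n(F/K)t^n\ge0$ for $0<t<1$.
\end{proof}

\subsection{Small modules}

For a finitely generated torsion module $W$ put
\[
\delta(W)=\inf\{\deg W'\mid W'\text{ is finitely presented, torsion, and maps onto }W\}.
\]

\begin{lemma}\label{lem-delta}
All modules below are finitely generated and torsion, except for $K$ and the $X_i$.
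\begin{enumerate}
\item $\delta(F/K)$ is the infimum of $\deg(F/J)$, where $J$ runs over the finitely generated submodules of $K$ of full rank.
\item $\delta$ is additive on direct sums, and $\delta(W/\bigcup_iX_i)=\inf_i\delta(W/X_i)$ for a chain of submodules $X_i\subset W$.
\item If $X\to W\to Y\to0$ is exact then $\delta(Y)\le\delta(W)\le\delta(X)+\delta(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A surjection from a finitely presented module to $F/K=\varinjlim F/J$ factors through a surjection to some $F/J$. This proves (1), and (2) follows.

In (3) the first inequality is clear. Let $X'\to X$ and $F/J\to Y$ be surjections from finitely presented torsion modules. Lift $F\to Y$ to $W$. For each $u$ in a finite generating set of $J$ choose $u'\in X'$ with the same image in $W$. The quotient $W'$ of $F\oplus X'$ by the elements $(u,-u')$ is finitely presented and maps onto $W$. It fits in an exact sequence $X'\to W'\to F/J\to0$, which gives the second inequality.
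\end{proof}

\begin{definition}
A module is \emph{small} if it is perfect, torsion and of degree zero. Equivalently, it is perfect of Gelfand-Kirillov dimension at most two.
\end{definition}

\begin{proposition}\label{prop-small}
A finitely generated torsion module $W$ with $\delta(W)<1$ is small. All submodules and quotients of a small module are small. In particular small modules are noetherian.
\end{proposition}

\begin{proof}
Write $W/H^0_\mm(W)=F/K$. This module has zero socle, and there is a $J$ as in Proposition \ref{prop-ineq} with $\deg(F/J)<1$. The left hand side of \eqref{eq-main} is an integer, so
\[
s_n(F/K)\le-\beta_{0,n}(K)\le0\qquad\text{for }n\gg0 .
\]
Since $\sum_ns_n(F/K)t^n\ge0$ for $0<t<1$, both $s_n(F/K)$ and $\beta_{0,n}(K)$ vanish for $n\gg0$. By Proposition \ref{prop-rank}(2), $F/K$ is small. As $F/K$ is finitely presented, $H^0_\mm(W)$ is finitely generated, hence finite dimensional. So $W$ is small.

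A small module has $\delta=0$. Therefore its quotients are small, and then so are its submodules.
\end{proof}

\begin{proposition}\label{prop-sat}
Let $W$ be a finitely generated torsion module with zero socle which is not small. If $\omega W$ is left bounded and locally finite then $s_n(\omega W)\ge1$ for $n\gg0$.
\end{proposition}

\begin{proof}
By \eqref{eq-tor} the module $M=\omega W$ has projective dimension at most two. So $s_n(M)\ge\deg M^{[n]}(n+1)$ for $n\gg0$. If $M^{[n]}$ has positive rank we are done by (D1). Suppose $M^{[n]}$ is torsion. For $n\gg0$ its image in $M$ contains $W$, so $M^{[n]}$ is not small. Hence $\deg M^{[n]}\ge1$ by Proposition \ref{prop-small}.
\end{proof}

\section{Proof of Theorem C}

We prove the following statement, which clearly implies Theorem C.

\begin{proposition}\label{prop-gap}
There is a $c_0>0$ such that every finitely generated torsion module of degree less than $c_0$ is small.
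\end{proposition}

\subsection{Counting linear conditions}\label{sec-tri}

Let $u_1,\ldots,u_w$ be elements of a module $W$. Put $J_0=A$ and $J_i=\ann(u_1,\ldots,u_i)$. We call the sequence \emph{triangular} if $u_iJ_{i-1}\ne0$ for all $i$. If $0\ne a\in J_w$ then $1\mapsto(u_i)_i$ defines a map
\begin{equation}\label{eq-tri}
A/aA\longrightarrow\bigoplus_{i=1}^wW(\deg u_i).
\end{equation}
Up to shifts, its image is filtered by the modules $u_iJ_{i-1}$ and its cokernel is filtered by the modules $W/u_iJ_{i-1}$.

\begin{lemma}\label{lem-count}
For every $\gamma>0$ there is a $c(\gamma)>0$ with the following property. Let $W$ be a non-zero cyclic torsion module with $\deg W<c(\gamma)$. Assume that $\deg a\ge\gamma w$ whenever $a\ne0$ annihilates a triangular sequence of length $w$ in $W$. Then chains of annihilators of sets of elements of $W$ have bounded length. In particular, for each submodule $X\subset W$ the module $A/\ann X$ embeds in a finite sum of shifts of $X$.
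\end{lemma}

\begin{proof}
We may assume that $W$ is generated in degree zero. Put $I_m=\ann(W_{\le m})$.

Suppose that $I_{m+1}\ne I_m$ for all $m\ge0$. Then there is an infinite triangular sequence $u_1,u_2,\ldots$ with $u_i\in W_{i-1}$. By hypothesis it defines an injection $A_n\to\bigoplus_{i=0}^{w-1}W_{n+i}$ whenever $n<\gamma w$. Hence
\[
\sum_{n<\gamma w}\dim A_n\le w\sum_{n<(\gamma+1)w}\dim W_n
\]
for all $w$. The left hand side grows like $w^4$. So $\sum_{n<N}\dim W_n\ge cN^3$ for $N\gg0$, where $c>0$ depends only on $A$ and $\gamma$. Use $h_W(t)\ge t^N\sum_{n<N}\dim W_n$ with $N=\lfloor1/(1-t)\rfloor$. We find a positive lower bound for $\deg W$ depending only on $A$ and $\gamma$, and we take it as $c(\gamma)$.

With this choice, $I_{m+1}=I_m$ for some $m\geq 0$. Then $A_1I_m\subset I_m$. So $I_m$ is a two-sided ideal and it annihilates $W$. It is non-zero by the Ore condition. Thus a single $a\ne0$ annihilates all triangular sequences, and their lengths are bounded. A strict chain of $w+1$ annihilators gives a triangular sequence of length $w$, so the lemma follows.
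\end{proof}

\subsection{A minimal counterexample}\label{sec-min}

Put $c_0=\min(c(1),1)$. Suppose that $W$ is a finitely generated torsion module with $\deg W<c_0$ which is not small. By Proposition \ref{prop-small}, not being small means $\delta\ge1$. By Lemma \ref{lem-delta}(2) and Zorn's lemma we may therefore assume that
\begin{equation}\label{eq-atom}
\text{$W$ is not small, and all proper quotients of $W$ are small.}
\end{equation}
Note that $W$ is not perfect, since $\deg W<1$.

No non-zero submodule of $W$ is small, and \eqref{eq-atom} passes to non-zero finitely generated submodules. So we are free to replace $W$ by a non-zero cyclic submodule, and we assume that $W$ is cyclic. As $W$ has zero socle, it is an essential submodule of $\omega W$. Hence $\omega W$ has no non-zero small submodule, and
\begin{equation}\label{eq-inj}
\text{a non-zero map from a submodule of $W$ to a shift of $\omega W$ is injective.}
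\end{equation}
In particular $W$ is uniform.

For a triangular sequence the cokernel of \eqref{eq-tri} is small. Lemma \ref{lem-delta} gives
\[
w\le w\,\delta(W)\le\delta(A/aA)\le\deg a .
\]
So Lemma \ref{lem-count} applies with $\gamma=1$. Choose an ideal $I$ which is maximal among the annihilators of non-zero submodules of $W$. Then $B=A/I$ is graded prime. After shrinking $W$ we may assume that all its non-zero submodules have annihilator $I$.

Now $B$ embeds in a finite sum of shifts of $W$. So $I\neq0$, the module $B_B$ has finite uniform dimension, and some non-zero right ideal of $B$ embeds in a shift of $W$. Shrinking and shifting $W$ once more, we may assume that
\[
\text{$W$ is a cyclic right ideal of $B$, contained in $B_{\ge1}$.}
\]
Let $0\ne X\subset W$. Since $B$ is prime there is an $x\in X$ with $xW\ne0$. By \eqref{eq-inj}, left multiplication by $x$ embeds a shift of $W$ in $X$.

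Taking $X=W$ we get an injective endomorphism $b$ of $W$ of some degree $e>0$. In particular $\dim W_{n+e}\ge\dim W_n$. We distinguish two cases.

\subsection{The case of unbounded growth}

Assume that $W$ does not have bounded growth. Then $\av(\dim X_n)=\infty$ for $X=W$, and hence for every non-zero submodule $X\subset W$.

\medskip\noindent\emph{Step 1. The ideal $I$ annihilates $\omega W$.}
The prime ring $B$ is infinite dimensional, so it has zero left socle. By the left hand version of \eqref{eq-av}, $\av(\dim(I/A_1I)_n)$ is finite. The same then holds for $I/A_{\ge m}I$ for each $m$.

Let $s\in\omega W$ and choose $m$ with $sA_{\ge m}\subset W$. The submodule $sI\subset\omega W$ is a shifted quotient of $I/A_{\ge m}I$. So it contains no non-zero submodule of $W$, and therefore $sI=0$.

\medskip\noindent\emph{Step 2. The module $\omega W$ is left bounded.}
Let $R=y_1W\oplus\cdots\oplus y_rW\subset B$ be a direct sum of non-zero right ideals of this form, with $r$ maximal. Every non-zero right ideal of $B$ contains some $yW\ne0$, so $R$ is essential in $B$.

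We claim that $sR\ne0$ for $0\ne s\in\omega W$. Suppose not, and choose $y\in B$ with $0\ne z=sy\in W$. The right annihilator of $z$ in $B$ contains $\{x\mid yx\in R\}$, so it is essential. Since $B$ is prime there is a $y'\in B$ with $zy'W\ne0$. By \eqref{eq-inj}, left multiplication by $zy'$ is injective on $W$. So the non-zero right ideal $y'W$ meets the annihilator of $z$ trivially. This contradiction proves the claim.

If $\omega W$ is not left bounded, the claim gives a non-zero map $W\to\omega W$, $x\mapsto sy_ix$, of negative degree $-f$. It is injective by \eqref{eq-inj}. In high degrees its image lies in $W$, since $W$ is finitely generated. Thus $\dim W_n\le\dim W_{n-f}$ for $n\gg0$, contrary to our assumption.

\medskip\noindent\emph{Step 3.}
There is an exact sequence
\[
0\to\omega W(-e)\xrightarrow{\,b\,}\omega W\to\omega(W/bW).
\]
The module $W/bW$ is small. So $\omega(W/bW)$ is locally finite and agrees with $W/bW$ in high degrees. By Step 2 it follows that $\omega W$ is locally finite, and for $n\gg0$
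\[
\dim(\omega W)_n-\dim(\omega W)_{n-e}\le\dim W_n-\dim W_{n-e}.
\]
Hence $\omega W/W$ has bounded growth. By Proposition \ref{prop-sat}
\[
\deg W=\lim\,(1-t)\sum_ns_n(\omega W)t^n\ge1 .
\]
This is a contradiction.

\subsection{The case of bounded growth}

Assume now that $W$ has bounded growth. Then $b:W_n\to W_{n+e}$ is bijective for $n\gg0$, so $b$ is an automorphism of $\omega W$.

A non-zero submodule $X\subset W$ contains a shift of $W$. Hence $\av(\dim(W/X)_n)=0$, and the cyclic module $W/X$ is finite dimensional. So $\pi W$ is simple. An endomorphism of $\pi W$ acts on $W_n$ for $n\gg0$ and has an eigenvalue there. Therefore $\End(\pi W)=k$.

Define submodules of $\omega W$ by
\[
Z=\bigcup_{i\ge0}b^{-i}W,\qquad\widetilde Z=\{s\in\omega W\mid sA_1\subset Z\}.
\]
Then $Z\cong Z(e)$ and $Z_n=W_n$ for $n\gg0$. The quotient $\widetilde Z/Z=\uExt^1_A(k,Z)$ is annihilated by $A_1$. Both $Z$ and $\widetilde Z$ are locally finite.

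For $n\gg0$ the numbers $\beta_{i,n}(W)=\beta_{i,n}(Z)$ are periodic in $n$. As $W$ is not perfect, Proposition \ref{prop-rank} shows that $\Tor_1^A(W,k)$ and $\Tor_3^A(W,k)$ are both infinite dimensional. Using \eqref{eq-tor} we get
\begin{equation}\label{eq-bad}
\av(\beta_{1,n}(W))>0,\qquad\widetilde Z/Z\ne0 .
\end{equation}

Below $W'$, $Z'$, $\widetilde Z'$ are obtained from $W$, $Z$, $\widetilde Z$ by a shift and a twist by a graded automorphism of $A$.

\begin{lemma}\label{lem-ext1}
The spaces $\Ext^1_A(W,Z')$ and $\Ext^1_A(W,\widetilde Z')$ are finite dimensional.
\end{lemma}

\begin{proof}
After a shift we have $W=A/K$. It suffices to show that $\Hom_A(K,\widetilde Z')$ is finite dimensional. Suppose it is not, and fix $0\ne a\in K$. For every $N$ there are $N$ linearly independent maps $K\to\widetilde Z'$ which vanish on $a$. Let $K'$ and $Y$ be the kernel and the image of the resulting map $K\to(\widetilde Z')^N$.

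The module $A/K'$ has zero socle and $aA\subset K'$. So \eqref{eq-av} gives
\[
\av(\beta_{0,n}(K'))\le\deg a .
\]

Since $\pi W'$ is simple with endomorphism ring $k$, we have $\pi Y=(\pi W')^N$. Thus $Y$ contains $(W'_{\ge m})^N=(Z'_{\ge m})^N$ for some $m\gg0$. Let $T$ be the quotient. It is a quotient of $K$, and $A_1$ annihilates $T_{\ge m}$. So $\dim T_n\le\beta_{0,n}(K)$ for $n>m$. The long exact sequences for $\Tor$ give, for $n\gg0$,
\[
N\beta_{1,n}(W')\le\beta_{2,n}(T)+\beta_{1,n}(Y)\le\beta_{2,n}(T)+\beta_{1,n}(K)+\beta_{0,n}(K').
\]
The Betti numbers of $K$ are bounded. So for $n\gg0$ the first two terms on the right are bounded by a constant which does not depend on $N$. Taking averages and letting $N$ tend to infinity contradicts \eqref{eq-bad}.
\end{proof}

By \eqref{eq-bad} and periodicity there is a $j$ such that
\[
\Ext^1_A(W,(\widetilde Z/Z)(j))=\Hom_k(\Tor_1^A(W,k),(\widetilde Z/Z)(j))
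\]
is infinite dimensional. By Lemma \ref{lem-ext1} it follows that
\begin{equation}\label{eq-inf}
\dim\Ext^2_A(W,Z(j))=\infty .
\end{equation}

We show that this is impossible. The bimodule resolution of $A$ gives a complex
\[
W\otimes V_\bullet\otimes(Z')^\vee .
\]
The duals of the graded pieces of its $i$-th homology are the spaces $\Ext^i_A(W,Z'(n))$. Let $x$ and $y$ act through $b$ on the first and the last factor. Then this is a complex of finitely generated free graded $k[x,y^{\pm1}]$-modules. Let $\rho_i(W')$ be the rank of its $i$-th homology. We have $\rho_i(W')=0$ if and only if this homology is locally finite. Hence $\rho_0(W')=0$, and $\rho_1(W')=0$ by Lemma \ref{lem-ext1}.

Specializing $x$ and $y$ to general scalars $\lambda$ and $\mu$ we find
\[
\rho_i(W')=\dim\Ext^i_A\bigl(W/(b-\lambda)W,\ W'/(b-\mu)W'\bigr),
\]
an $\Ext$ group between finite dimensional ungraded modules. So \eqref{eq-cy} gives $\rho_{4-i}(W)=\rho_i(W^\nu)$, and therefore $\rho_3(W)=\rho_4(W)=0$. Finally $\sum_i(-1)^i\rho_i(W)=0$, because $p(1)=0$. Thus $\rho_2(W)=0$, which contradicts \eqref{eq-inf}.

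This completes the proof of Proposition \ref{prop-gap} and of Theorem C. \qed

\section{Coherence}

\subsection{Extensions of small modules}

For a perfect module $M$, biduality gives a spectral sequence
\begin{equation}\label{eq-ss}
E^iE^jM\Rightarrow M,\qquad d_2:E^iE^jM\to E^{i+2}E^{j+1}M,
\end{equation}
in which only terms with $i=j$ survive. If $M$ is torsion then the terms with $i=0$ or $j=0$ vanish, and there is a functorial edge map $M\to E^1E^1M$.

We call a perfect module $Z$ \emph{punctual} if $E^iZ=0$ for $i\le2$, that is, if $H^i(Z)=0$ for $i>0$. Then $\chi_Z(n)=\dim(\omega Z)_n\ge0$ for all $n\in\mathbb Z$. A non-negative quasi-polynomial of degree at most one is bounded, so
\begin{equation}\label{eq-punct}
\text{a small punctual module has bounded growth.}
\end{equation}

\begin{proposition}\label{prop-e1}
If $N$ is small then $E^1N=0$.
\end{proposition}

\begin{proof}
By \eqref{eq-e1} we must show that $Q/A$ has no non-zero small submodule $U$. Such a $U$ lies in some $L=x^{-1}A/A$ with $0\neq x\in A$. As $\omega L=L$, the module $\omega U\subset L$ is left bounded. By Lemma \ref{lem-points} we have $\GKdim U=2$.

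The multiplicity $\sum_ns_n(U)$ is then a positive integer. Choose $U$ cyclic and of minimal multiplicity. Every proper quotient of $U$ has multiplicity zero, hence bounded growth, and so it has no non-zero map to a shift of $Q/A$.

The quotient $\omega U/U$ is finite dimensional. So $\omega U$ is small and has projective dimension at most two. Hence
\[
Z=E^2U=E^2(\omega U)
\]
is a finitely presented left module. By \eqref{eq-degdual} we have $\deg Z=\deg E^1U$. Call this number $\gamma$.

\medskip\noindent\emph{Step 1. We have $\gamma=0$.}
Suppose $\gamma>0$. Apply $\uHom_A(-,Q/A)$ to the map \eqref{eq-tri} of a triangular sequence in $U$. This functor vanishes on the cokernel. So a sum of $w$ shifts of $E^1U$ embeds in $E^1(A/aA)$, and $\deg a\ge\gamma w$. By Lemma \ref{lem-count}, the algebra $B=A/\ann U$ embeds in a finite sum of shifts of $U$. It therefore has linear growth. By the left hand version of Theorem C, $B$ is a perfect left $A$-module.

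We now argue as in \cite[\S8]{AZ}. For $j>0$ the spaces $\Tor_j^A(A/A_{\ge n},B)$ are finite dimensional and live in degrees $\ge n$. So in this inverse system the transition map from $n'$ to $n$ vanishes for $n'\gg n$. The change of rings spectral sequence gives
\[
H^i_\mm(U)=\varinjlim\uExt^i_B(B/B_{\ge n},U),
\]
which is a $B$-module. By \eqref{eq-ld} a twist of $Z$ is a finitely generated left $B$-module. Hence $\gamma=\deg Z=0$, a contradiction.

\medskip\noindent\emph{Step 2.}
By Step 1 and Proposition \ref{prop-small} the module $Z$ is small. Apply \eqref{eq-ss} to $\omega U$, for which only $j=1,2$ occur. We find that $E^1Z=0$ and that $E^2Z$ is the kernel of the edge map of $\omega U$. This kernel is zero, since $\omega U\subset L$ and the edge map of $L$ is an isomorphism. So $Z$ is punctual, and it has bounded growth by \eqref{eq-punct}.

By \eqref{eq-ld}, $H^1(U)$ has bounded growth and $H^3(U)=0$. So $\chi_U$ is bounded from below on $\mathbb Z$. This is impossible for a quasi-polynomial of degree one.
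\end{proof}

\subsection{Finitely presented modules are perfect}

\begin{proposition}\label{prop-coh}
The kernel of a map between finitely generated free modules is perfect. Hence finitely presented modules are perfect and form an abelian category, and $E^iM$ is perfect whenever $M$ is.
\end{proposition}

\begin{proof}
Let $K$ and $C$ be the kernel and the cokernel of the map. We check the hypothesis of Lemma \ref{lem-crit} for $K$. We have $H^1_\mm(K)=0$, and $H^2_\mm(K)=H^0_\mm(C)$ is locally finite.

If $R$ is any module of finite rank then $E^0R$ embeds in the dual of a free submodule of full rank, so it is locally finite. By \eqref{eq-ld} this shows that $H^4_\mm(K)$ is locally finite. It also shows that $H^3_\mm(J)$ is locally finite for each finitely generated $J=F/R$, since $E^1J$ is a quotient of $E^0R$.

Write $K$ as the union of an ascending chain of finitely generated submodules $K_n$ of full rank. Their degrees increase and are bounded by $\deg K$. So there is an $m$ such that $\deg(K_n/K_m)<c_0$ for all $n\ge m$. By Propositions \ref{prop-gap} and \ref{prop-e1} we have $H^3_\mm(K_n/K_m)=0$. In the limit, $H^3_\mm(K/K_m)=0$. Thus $H^3_\mm(K)$ is a quotient of $H^3_\mm(K_m)$, and it is locally finite.
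\end{proof}

\section{Proof of Theorems A and B}

\subsection{Sections of negative degree}

\begin{lemma}\label{lem-neg}
Let $Y$ be a torsion module without non-zero small submodules, such that $\dim Y_0<\infty$. Then $\dim Y_{-n}=O(n)$ for $n\to\infty$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop-gap} every non-zero cyclic submodule of $Y$ has degree at least $c_0$. If $a\neq 0$ annihilates a triangular sequence of length $w$ in $Y$, the filtration on the image of \eqref{eq-tri} therefore gives $\deg a\ge c_0w$.

Let $n\gg0$. Since $\dim A_n$ grows like $n^3$, any $\lfloor n/c_0\rfloor+1$ elements of $Y_{-n}$ are annihilated by a non-zero element of $A_n$. So triangular sequences in $Y_{-n}$ have length at most $n/c_0$. A maximal one has the same annihilator $J$ as $Y_{-n}$. Hence
\[
\dim(A/J)_n\le(n/c_0)\dim Y_0 .
\]
As $Y$ has zero socle, $Y_{-n}$ embeds in $\Hom_k((A/J)_n,Y_0)$. This proves the lemma.
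\end{proof}

Let $M$ be perfect and torsion. Dividing out $H^0_\mm(M)$ does not change $E^iM$ for $i\le3$. If $M$ has zero socle then only $j=1,2,3$ occur in \eqref{eq-ss}. We read off that $E^3M$ is punctual, and that for $M$ with zero socle there is an exact sequence
\begin{equation}\label{eq-seq}
0\to E^1E^2M\to E^3E^3M\to M .
\end{equation}
By \eqref{eq-e1} the module $E^1M$ embeds in a finite sum of shifts of $Q/A$. So by Proposition \ref{prop-e1}
\begin{equation}\label{eq-pure}
\text{$E^1M$ has no non-zero small submodule.}
\end{equation}

\begin{proposition}\label{prop-e3}
If $M$ is perfect and torsion then $E^3M$ has bounded growth. Equivalently, $\dim(\omega M)_n$ is bounded for $n\le0$.
\end{proposition}

\begin{proof}
The equivalence follows from \eqref{eq-ld}. By \eqref{eq-punct} it suffices to show that $E^3M$ is small. We may assume that $M$ has zero socle.

Assume first that $M$ is small, and put $Z=E^3E^3M$. Let $N$ be the sum of all small submodules of $Z$. By \eqref{eq-seq} and \eqref{eq-pure} it embeds in $M$, so it is small. The module $Z/N$ has no non-zero small submodule. It is punctual, since $Z$ is punctual and $H^2(N)=H^3(N)=0$. Lemma \ref{lem-neg}, applied to $\omega(Z/N)$, shows that $\chi_{Z/N}$ has degree at most one. So $Z$ is small. By \eqref{eq-degdual} for the punctual module $E^3M$ we get $\deg E^3M=\deg Z=0$.

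Now let $M$ be arbitrary, and let $T$ be the sum of all small submodules of $\omega M$. Small modules are finitely presented and closed under extensions, so $\omega M/T$ has no non-zero small submodule. By Lemma \ref{lem-neg}, $\dim(\omega M/T)_{-n}=O(n)$.

The module $T_0A$ is small, and $T_{-n}\subset\omega(T_0A)$ for $n\ge0$. So $\dim T_{-n}$ is bounded, by the first case. Hence $\dim(\omega M)_{-n}=O(n)$, and $E^3M$ is small.
\end{proof}

\begin{proposition}\label{prop-gk}
If $M$ is perfect then $\GKdim E^iM\le4-i$ for $0\le i\le4$.
\end{proposition}

\begin{proof}
The module $E^1M$ is torsion and $E^4M$ is finite dimensional, so only $i=2,3$ need an argument. For these we may divide $M$ by a free submodule of full rank, and then by $H^0_\mm$. So assume that $M$ is torsion with zero socle. The case $i=3$ is Proposition \ref{prop-e3}.

Put $N=E^2M$. By \eqref{eq-seq} and Proposition \ref{prop-e3} the module $E^1N$ is small, so it vanishes by \eqref{eq-pure}. Thus $H^2(N)=0$ and $\chi_N(n)\le\dim(\omega N)_n$. The right hand side is bounded for $n\le0$, again by Proposition \ref{prop-e3}. Now $\chi_N$ has degree at most two and is non-negative for $n\gg0$. So it has degree at most one.
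\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem A]
A connected graded algebra is right noetherian as soon as its graded right ideals are finitely generated. By symmetry it therefore suffices to show that an ascending chain $0\ne K_1\subset K_2\subset\cdots$ of finitely generated graded right ideals is stationary.

The degrees of the $K_n$ are non-positive integers and they increase with $n$. So there is an $m$ such that $K_n/K_m$ is small for all $n\ge m$. Put $M=A/K_m$ and let $N$ be the kernel of the edge map $M\to E^1E^1M$. By \eqref{eq-pure}, $N$ contains all $K_n/K_m$.

By \eqref{eq-ss} the module $N$ is filtered by subquotients of the $E^iE^iM$ with $i\ge2$. These are small by Proposition \ref{prop-gk}. So $N$ is small, and it is noetherian by Proposition \ref{prop-small}.
\end{proof}

\begin{proof}[Proof of Theorem B]
All finitely generated modules are now perfect, and the inequalities are Proposition \ref{prop-gk}. By \eqref{eq-ss}, $M$ is filtered by subquotients of the $E^iE^iM$ with $i\ge j(M)$. Hence $\GKdim M\le4-j(M)$.

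It remains to show that $E^iM=0$ if $\GKdim M<4-i$. This is clear for $i=0$ and $i=3$, and for $i=1$ it is Proposition \ref{prop-e1}. So assume that $\GKdim M\le1$ and put $N=E^2M$. We may assume that $M$ has zero socle. Since
\[
\dim H^1(M)_n=\dim(\omega M)_n-\chi_M(n),
\]
Proposition \ref{prop-e3} shows that $N$ has bounded growth. As $E^1M=0$, the spectral sequence \eqref{eq-ss} gives $E^3N=E^4N=0$. This means that $\omega N=N$. By Lemma \ref{lem-points} the module $N$ is finite dimensional, and so $N=\omega N=0$.

Finally, a non-zero submodule of $E^iM$ has Gelfand-Kirillov dimension at most $4-i$, so its $j$-number is at least $i$. This is the Auslander condition for graded modules. For a noetherian connected graded algebra the Auslander and Cohen-Macaulay conditions may be tested on graded modules \cite{Le}.
\end{proof}

\end{document}
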